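# A dichotomy for Presburger and mixed-integer constraints with addition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodirsky, Martin, Mamino and Mottet proved that every expansion of $(\mathbb Z;+)$ by finitely many relations definable in $(\mathbb Z;+,1)$ has a constraint satisfaction problem that is in P or NP-complete. We prove this dichotomy for full Presburger arithmetic, including the order, and give an explicit and effective classification. The dichotomy holds more generally for semilinear relations on any group $\mathbb Q^a\times\mathbb Z^b\times T$ with $T$ finite abelian. It needs only the relation $x-y+z=w$ in place of addition, and it extends to promise problems.

## 1. Introduction

All structures have finite relational signatures. The problem $\mathrm{CSP}(\mathbb A)$ asks whether a given conjunction of constraints $R(x_1,\dots,x_k)$ is satisfiable in $\mathbb A$. Suppose that every instance satisfiable in $\mathbb A$ is satisfiable in $\mathbb B$. The promise problem $\mathrm{PCSP}(\mathbb A,\mathbb B)$ then asks to distinguish instances satisfiable in $\mathbb A$ from instances unsatisfiable in $\mathbb B$.

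### Previous results

Jonsson and Lööw [JL] proposed studying the CSPs of structures definable in Presburger arithmetic $(\mathbb Z;+,<,1)$, and identified tractable and hard Horn fragments. The closest classification results are the following.

- Bodirsky, Martin, Mamino and Mottet [BMMM] proved the dichotomy for expansions of $(\mathbb Z;+)$ definable in $(\mathbb Z;+,1)$. This allows addition but no order.
- Bodirsky, Martin and Mottet [BMM] classified the structures definable in $(\mathbb Z;<)$; see Pieper [P] for a corrected proof. This allows order but no addition.
- Jonsson and Thapper [JT], extending [BJO], proved the dichotomy for expansions of $(\mathbb Q;+)$ definable in $(\mathbb Q;+,<,1)$. This allows no integrality conditions.
- Larrauri, Mottet and Živný [LMZ] proved a promise dichotomy for expansions of monoids when $\mathbb A$ is finitely generated and $\mathbb B$ is finite.

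To my knowledge, the case of the integers with both addition and order has remained open.

### New results

A *numeric group* is a group $G=\mathbb Q^a\times\mathbb Z^b\times T$ with $T$ finite abelian. A relation $R\subseteq G^k$ is *semilinear* if membership of $x$ in $R$ depends only on

- the coset $x+qG^k$, for some integer $q\ge1$ called a *modulus*, and
- the signs, in $\{-,0,+\}$, of finitely many rational affine functions of the $\mathbb Q$- and $\mathbb Z$-coordinates of $x$, called the *tests* of $R$.

By quantifier elimination, the semilinear relations on $\mathbb Z^b$ are exactly the Presburger-definable ones. Those on $\mathbb Q^a$ are exactly the ones definable in $(\mathbb Q;+,<,1)$. A structure is semilinear if all its relations are. *Addition* is the relation $x+y=z$, and *affine addition* is the relation $x-y+z=w$.

**Theorem 1.** *Let $\mathbb A$ be a semilinear structure on a numeric group that contains addition or affine addition. Then $\mathrm{CSP}(\mathbb A)$ is in P or NP-complete.*

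*More generally, let $\mathbb A,\mathbb B$ be semilinear structures on numeric groups, in the same signature, such that every instance satisfiable in $\mathbb A$ is satisfiable in $\mathbb B$. If some symbol denotes addition in both, or affine addition in both, then $\mathrm{PCSP}(\mathbb A,\mathbb B)$ is in P or NP-hard.*

Theorem 1 contains the dichotomies of [BMMM] and [JT], and its proof uses neither. The dividing line is given in Theorem 3.

For expansions of $(\mathbb Z;+)$ we make the dividing line explicit. Consider conjunctions of clauses $(e_1\wedge\dots\wedge e_p)\to\psi$, where $p\ge0$ and all coefficients are integers. A relation defined by such a conjunction is

- *affine Horn* if the premises $e_i$ are linear equations and each conclusion $\psi$ is a linear equation or a linear congruence;
- *conic Horn* if the premises are homogeneous linear equations and each conclusion is a homogeneous inequality $\sum a_ix_i\ge0$ or a linear congruence.

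Congruences may be inhomogeneous, so "false" is an allowed conclusion. If $R\subseteq\mathbb Z^k$ has modulus $q$ and $a\in\mathbb Z/q\mathbb Z$, put
$$R^{[a]}=\{x\in\mathbb Z^k:\lambda x\in R\text{ for all sufficiently large }\lambda\equiv a \pmod q\}.$$

**Theorem 2.** *Let $\mathbb A$ be an expansion of $(\mathbb Z;+)$ by finitely many Presburger-definable relations, with common modulus $q$. Then $\mathrm{CSP}(\mathbb A)$ is in P in each of the following cases.*

1. *Every nonempty relation contains the zero tuple.*
2. *Every relation is affine Horn.*
3. *There is $a\in\mathbb Z/q\mathbb Z$ such that, for every relation $R$, we have $R\subseteq R^{[a]}$ and $R^{[a]}$ is conic Horn.*

*Otherwise $\mathrm{CSP}(\mathbb A)$ is NP-complete. A correct verdict, "in P" or "NP-complete", can be computed from formulas defining $\mathbb A$.*

For example, $(\mathbb Z;+,\le,\ne,\text{odd},x\ge2y+5)$ falls under case 3 with $q=2$ and $a=1$. Its last relation becomes $x>2y$.

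### Method and standard tools

We study polymorphisms from finite pieces of $\mathbb A$ to $\mathbb B$. They are affine maps. If they all have a heavy coefficient, we reduce from Label Cover. Otherwise we use them to round a polynomial-time relaxation.

The hardness proof uses the standard polymorphism reduction [BBKO] and Khot's idea of smooth Label Cover [K]. Banakh and Kozik [BK] used smoothness for Boolean promise problems with threshold polymorphisms. The algorithm combines iterated affine hulls, as in [JT], with linear programming followed by linear Diophantine equations, as in [BGWZ].

We use the following published results.

**(T1)** [ALMSS, AS, R] A Label Cover instance is a bipartite multigraph with a map $\pi_e$ from left labels to right labels on each edge $e$. A labelling satisfies $e$ if $\pi_e$ sends the label of its left end to the label of its right end. For every $\varepsilon>0$ there are finite label sets for which it is NP-hard to distinguish fully satisfiable instances from those in which at most an $\varepsilon$ fraction of the edges can be satisfied.

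**(T2)** [L] Mixed-integer linear programs in fixed dimension can be solved in polynomial time.

**(T3)** [GLS, Chapter 6] For rational polyhedra, a polynomial bound on the encoding size of each generating point and ray gives such a bound for each defining inequality, and conversely. Given such a bound, optimization and separation are polynomial-time equivalent. Either oracle allows one to test emptiness and compute the affine hull in polynomial time.

**(T4)** [KB] Systems of linear equations can be solved over $\mathbb Z$ in polynomial time. Additional rational unknowns can first be removed by Gaussian elimination.

We write $\operatorname{aff}_{\mathbb Z}S$ for the set of integer combinations of elements of $S$ with coefficient sum $1$.

## 2. The criterion

Affine addition is defined by $\exists u\,(x+z=u\wedge y+w=u)$. Adding it to structures that contain addition therefore does not change the complexity. So assume that one symbol denotes affine addition in both $\mathbb A$ and $\mathbb B$. Let $G$ be the domain of $\mathbb B$.

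Write the finite factor of the domain of $\mathbb A$ as a quotient of a finitely generated free abelian group, and pull all relations back. This preserves semilinearity and the set of satisfiable instances. We may thus assume that $\mathbb A$ has domain
$$F=\mathbb Q^a\times\mathbb Z^b\subseteq\mathbb R^d,$$
and that its distinguished relation *contains* the affine addition of $F$. Fix a common modulus $q$ for all relations of $\mathbb A$ and $\mathbb B$.

For an integer $s\ge1$ let
$$F_s=(\tfrac1{s!}\mathbb Z)^a\times\mathbb Z^b,\qquad A_s=F_s\cap[-s,s]^d.$$
Let $\mathbb A_s$ be the finite substructure of $\mathbb A$ induced on $A_s$. An *$s$-local polymorphism* is a homomorphism $f:\mathbb A_s^I\to\mathbb B$, where $I$ is a finite nonempty set.

Such an $f$ is affine. Indeed, if $e$ is a standard generator of the lattice $F_s^I$ and $x,x+e\in A_s^I$, then the distinguished relation gives $f(x+e)-f(x)=f(e)-f(0)$. The box $A_s^I$ is connected by such steps. Hence there is a unique expression
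$$f(x)=g+\sum_{i\in I}m_i(x_i),\qquad g\in G,\quad m_i\in H:=\operatorname{Hom}(F_s,G).$$
We apply elements of $H$, and add $g$, to tuples coordinatewise.

For $\pi:I\to J$, the *minor* $f^\pi(x)=f(x\circ\pi)$ has coefficients $m^\pi_j=\sum_{\pi(i)=j}m_i$. We write $m=\sum_i m_i$.

Since $H\cong G^d$, the real vector space $H^*=\operatorname{Hom}(H,\mathbb R)$ has finite dimension $D$, and $H/qH$ is finite. Let $Q$ be the order of $H/qH$ and $\kappa$ its number of subgroups. Given $f$, put
$$\|\ell\|=\sum_{i\in I}|\ell(m_i)|\qquad(\ell\in H^*).$$

**Definition.** Let $N$ be a positive integer. An index $i$ is *$N$-heavy* for $f$ if at least one of the following holds.

- **(H1)** Some $\ell\in H^*$ satisfies $|\ell(m_i)|>\|\ell\|/N$.
- **(H2)** There is a subgroup $K$ with $qH\le K\le H$ such that $m_i\notin K$, and $m_j\notin K$ for at most $N$ indices $j$.

The map $f$ is *$N$-diffuse* if it has no $N$-heavy index. The pair $(\mathbb A,\mathbb B)$ is *diffuse* if it has an $N$-diffuse $s$-local polymorphism for all $s$ and $N$.

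**Theorem 3.** *If $(\mathbb A,\mathbb B)$ is diffuse, the algorithm of Section 4 solves $\mathrm{PCSP}(\mathbb A,\mathbb B)$ in polynomial time. Otherwise $\mathrm{PCSP}(\mathbb A_s,\mathbb B)$ is NP-hard for some $s$, and hence so is $\mathrm{PCSP}(\mathbb A,\mathbb B)$.*

Theorem 1 follows from Theorem 3 together with membership of $\mathrm{CSP}(\mathbb A)$ in NP (Lemma 6).

## 3. Hardness

**Lemma 4.** *A local polymorphism has at most $N(D+\kappa)$ indices that are $N$-heavy.*

*Proof.* At most $N\kappa$ indices satisfy (H2). For (H1) we use an Auerbach basis. The space
$$E=\{(\ell(m_i))_{i\in I}:\ell\in H^*\}$$
has dimension $e\le D$, and we may assume $e>0$. Choose $b_1,\dots,b_e$ in its $\ell_1$ unit ball so as to maximize the absolute value of their determinant.

By Cramer's rule, every $w$ in that ball has coordinates in $[-1,1]$ with respect to this basis. Thus $|w_i|\le\rho_i:=\sum_j|(b_j)_i|$. An index satisfying (H1) therefore has $\rho_i>1/N$. Since $\sum_i\rho_i\le D$, there are at most $ND$ such indices. ∎

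**Lemma 5.** *Let $i$ be $N$-heavy for $f$. Let $\pi$ be a random map on $I$ with $\Pr[\pi(j)=\pi(i)]\le1/(4N)$ for every $j\ne i$. Then $\pi(i)$ is $2N$-heavy for $f^\pi$ with probability at least $1/2$.*

*Proof.* Suppose $\ell$ witnesses (H1). The sum of $|\ell(m_j)|$ over those $j\ne i$ with $\pi(j)=\pi(i)$ has expectation at most $\|\ell\|/(4N)$. By Markov's inequality, it is at most $\|\ell\|/(2N)$ with probability at least $1/2$. In that event
$$|\ell(m^\pi_{\pi(i)})|>\frac{\|\ell\|}{2N}\ge\frac1{2N}\sum_j|\ell(m_j^\pi)|.$$

Suppose $K$ witnesses (H2). With probability at least $3/4$, no other index $j$ with $m_j\notin K$ has the same image as $i$. Then $m^\pi_{\pi(i)}\notin K$, and at most $N$ coefficients of $f^\pi$ lie outside $K$. ∎

**Proof of the hardness part of Theorem 3.** Choose $s$ and $N$ such that every $s$-local polymorphism has an $N$-heavy index. Put $C=2N(D+\kappa)$ and $t=4N$. Take an instance from (T1) with $\varepsilon<1/(2C)$.

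*Smoothing.* We form a new Label Cover instance. For every sequence of edges $e_1=(u_1,v_1),\dots,e_t=(u_t,v_t)$ and every $j\in\{1,\dots,t\}$, create an edge
$$(u_1,\dots,u_t)\longrightarrow(j;u_1,\dots,u_{j-1},v_j,u_{j+1},\dots,u_t).$$
Labels are $t$-tuples of old labels. The map on this edge applies $\pi_{e_j}$ in position $j$ and the identity elsewhere.

Full satisfiability is preserved. So is the upper bound $\varepsilon$. To see this, fix a new labelling, an index $j$, and all $e_i$ with $i\ne j$. Reading position $j$ gives a labelling of the old instance that satisfies $e_j$ whenever the corresponding new edge is satisfied.

For a uniformly random edge at a given new left vertex, $j$ is uniform. Two distinct labels of that vertex therefore have the same image with probability at most $1/t$.

*Reduction.* For each new vertex $w$, with label set $I_w$, introduce variables $(w,x)$ for $x\in A_s^{I_w}$. Impose on them all constraints that hold in $\mathbb A_s^{I_w}$. For each edge $(u,v)$ with map $\pi$ and each $x\in A_s^{I_v}$, identify $(v,x)$ with $(u,x\circ\pi)$. The construction takes polynomial time.

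A labelling $(i_w)$ satisfying all edges gives the solution $(w,x)\mapsto x_{i_w}$ in $\mathbb A_s$.

Conversely, a solution in $\mathbb B$ gives $s$-local polymorphisms $f_w$ with $f_v=f_u^\pi$ on each edge. Label each left vertex $u$ by an $N$-heavy index of $f_u$. Label each right vertex $v$ by a uniformly random $2N$-heavy index of $f_v$; one exists because $N$-heavy indices are $2N$-heavy. By Lemmas 4 and 5, the expected fraction of satisfied edges is at least $1/(2C)>\varepsilon$. Thus negative Label Cover instances give instances unsatisfiable in $\mathbb B$. ∎

## 4. The algorithm

Consider an instance with $n$ variables, each of which occurs in a constraint. Regard assignments as points of $F^n\subseteq\mathbb R^{dn}$. For a constraint $c$, let $k_c$ be its arity and $R_c^{\mathbb A},R_c^{\mathbb B}$ its relations. Write $x^c$ for the tuple that $x$ assigns to the scope of $c$. The map $x\mapsto x^c$ is linear, and we also apply it to sets.

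A rational vector has *height at most $\beta$* if it equals $z/\lambda$, where $z$ is an integer vector with $\|z\|_\infty\le\beta$ and $\lambda\in\{1,\dots,\beta\}$. The following bound is standard.

**Lemma 6.** *There is a polynomial $p_0$ such that every instance of size $L$ satisfiable in $\mathbb A$ has a solution of height at most $\beta=2^{p_0(L)}$. In particular, $\mathrm{CSP}(\mathbb A)$ is in NP.*

*Proof.* Fix the cosets and test signs of one solution. They form a mixed-integer linear system, in which congruences are expressed by extra integer variables. Replace each strict inequality $\phi>0$ by $\phi\ge\epsilon$, where $\epsilon$ is a new variable with $0\le\epsilon\le1$.

By (T3), the underlying polyhedron is generated by points and integer rays of polynomial size. These rays have $\epsilon$-coordinate zero. Take a mixed-integer solution with $\epsilon>0$. By Carathéodory's theorem, subtracting integer multiples of the rays gives such a solution whose coordinates are at most exponentially large. Fix its integer coordinates and maximize $\epsilon$. This linear program has an optimal solution of polynomial size. ∎

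**Algorithm.** Start with $W_c=\mathbb R^{dk_c}$ for every constraint $c$.

1. Put
$$X_c=R_c^{\mathbb A}\cap W_c\cap[-\beta,\beta]^{dk_c},\qquad P_c=\overline{\operatorname{conv}}\,X_c,$$
$$P=\{x\in\mathbb R^{dn}:x^c\in P_c\text{ for all }c\}.$$
Reject if $P$ is empty. Otherwise compute $V=\operatorname{aff}P$.
2. Replace each $W_c$ by the affine hull of the points of height at most $\beta$ in $V^c$. If some $W_c$ changed, return to step 1.
3. Accept if and only if there is $x_0\in V\cap F^n$ such that $x_0^c\in\operatorname{aff}_{\mathbb Z}X_c+qF^{k_c}$ for all $c$.

The height restriction in step 2 prevents encoding sizes from growing from round to round.

**Lemma 7.** *The algorithm runs in polynomial time and accepts every instance satisfiable in $\mathbb A$.*

*Proof.* Let $x$ be a solution of height at most $\beta$. By induction, $x^c\in X_c$ for all $c$ and $x\in P$ in every round. The choice $x_0=x$ passes step 3.

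Before each update we have
$$V^c\subseteq\operatorname{aff}X_c\subseteq W_c.\tag{1}$$
So the spaces $W_c$ only shrink, and there are at most $1+\sum_c(dk_c+1)$ rounds. Each $W_c$ is stored as the affine hull of at most $dk_c+1$ points of height at most $\beta$. Its encoding size therefore has a polynomial bound independent of the round. It remains to implement each step. Note that the dimensions $dk_c$ are bounded by a constant.

*Step 1.* The set $X_c$ is a union of boundedly many pieces. Each piece is given by a coset condition on the integer coordinates and by strict and weak linear inequalities of polynomial size.

For one piece, Fourier–Motzkin elimination describes the integer coordinates over which the fibre is nonempty. Strict inequalities in integer coordinates can be made weak by clearing denominators and shifting by one. Add this description to the system of the piece, and then make its original strict inequalities weak. There are only finitely many fibres, so the resulting system describes the closure of the piece.

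Thus $P_c$ is the convex hull of boundedly many bounded mixed-integer sets in fixed dimension. It is a polytope, and its vertices have polynomial size because they are vertices of fibres. By (T2) we can test its emptiness and optimize over it. By (T3) we can separate over each $P_c$, hence over $P$, and so test emptiness of $P$ and compute $V$.

*Step 2.* Find affinely independent points greedily. The search for a point $z/\lambda\in V^c$ of height at most $\beta$ outside the affine hull of the points already found consists of boundedly many integer programs in $(z,\lambda)$. Apply (T2).

*Step 3.* Use (T2) to find the cosets of $qF^{k_c}$ that meet $X_c$, and choose representatives $r_{cj}$ of them. The condition for $c$ becomes
$$x_0^c=\sum_j a_{cj}r_{cj}+qz_c,\qquad\sum_j a_{cj}=1,\qquad a_{cj}\in\mathbb Z,\quad z_c\in F^{k_c}.$$
Together with the equations of $V$, this is a system covered by (T4). ∎

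**Lemma 8.** *If the algorithm accepts, there are a simplex $U$ with $\operatorname{aff}U=V$, a point $x_0\in V\cap F^n$, and finite sets $S_c\subseteq R_c^{\mathbb A}$ such that, for every $c$,*

- **(C1)** $U^c\subseteq\operatorname{conv}S_c$;
- **(C2)** $S_c\subseteq V^c$;
- **(C3)** $x_0^c\in\operatorname{aff}_{\mathbb Z}S_c+qF^{k_c}$.

*Proof.* In the last round $W_c\subseteq V^c$, so equality holds throughout (1). The convex sets $P^c\subseteq P_c$ therefore have the same affine hull. Hence
$$(\operatorname{relint}P)^c=\operatorname{relint}(P^c)\subseteq\operatorname{relint}P_c\subseteq\operatorname{conv}X_c.$$
The last inclusion holds because a convex set and its closure have the same relative interior.

Take a simplex $U\subseteq\operatorname{relint}P$ spanning $V$, and take $x_0$ from step 3. Finitely many points of $X_c$ suffice for (C1) and (C3). Condition (C2) holds for every subset of $X_c$. ∎

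## 5. Rounding

The next lemma approximates fractional distributions of the coefficients of a diffuse map by actual minors, with prescribed residues. Its vertex argument is the familiar one behind the Shapley–Folkman lemma.

**Lemma 9.** *Let $f$ be $N$-diffuse.*

**(a)** *For any real numbers $(\tau_i)_{i\in I}$ there is $Y\in H$ such that, for all $\ell\in H^*$,*
$$\Big|\ell(Y)-\sum_i\tau_i\ell(m_i)\Big|\le D\|\ell\|/N.$$

**(b)** *Let $S$ be a set of size $h$, and suppose $N\ge Qqh$. Let $t_{ir}\ge0$, for $i\in I$ and $r\in S$, satisfy $\sum_r t_{ir}=1$ for each $i$. Let $(a_r)_{r\in S}$ be integers with sum $1$. Then there is $\pi:I\to S$ such that, for all $r\in S$ and $\ell\in H^*$,*
$$m_r^\pi\equiv a_rm\pmod{qH},\qquad\Big|\ell(m_r^\pi)-\sum_i t_{ir}\ell(m_i)\Big|\le h(D+Qq)\|\ell\|/N.$$

*Proof.* Let $\bar m_i\in\mathbb R^D$ list the values of a basis of $H^*$ at $m_i$. Diffuseness gives $|\ell(m_i)|\le\|\ell\|/N$ for all $i$ and $\ell$.

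(a) Write $\sum_i\tau_i\bar m_i$ as a real combination of at most $D$ of the vectors $\bar m_i$. Round its coefficients down, and let $Y$ be the corresponding integer combination of the $m_i$.

(b) Consider the polytope of nonnegative matrices $(t'_{ir})$ with row sums $1$ and with $\sum_i t'_{ir}\bar m_i=\sum_i t_{ir}\bar m_i$ for all $r$. A vertex $t'$ has at most $|I|+Dh$ nonzero entries. So all but at most $Dh$ of its rows are unit vectors. Assign each index with such a row to the position of its $1$. Assign the other indices arbitrarily.

We now correct the residues. Call a coset of $qH$ *frequent* if it contains $m_i$ for at least $qh$ indices $i$. Let $K$ be the subgroup generated by $qH$ and the frequent cosets. Fewer than $Qqh\le N$ indices have $m_i\notin K$. Since no index satisfies (H2), all $m_i$ lie in $K$.

Withdraw the assignments of $qh$ indices from each frequent coset, and fix $r_0\in S$. For each $r\ne r_0$, the difference between $a_rm$ and the sum currently assigned to $r$ lies in $K$. Modulo $qH$, it is a combination of frequent cosets with coefficients in $\{0,\dots,q-1\}$. Assign the corresponding numbers of withdrawn indices to $r$. Finally, assign all remaining indices to $r_0$. Its residue is correct because $\sum_r a_r=1$.

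The resulting $0/1$ matrix differs from $t'$ in at most $Dh+Qqh$ rows. Each such row contributes an error of at most $\|\ell\|/N$. ∎

**Proposition 10.** *If $(\mathbb A,\mathbb B)$ is diffuse, every accepted instance is satisfiable in $\mathbb B$.*

*Proof.* We construct one assignment and show that, on each constraint, it has the same residue and test signs as some tuple of $R_c^{\mathbb B}$.

Take $U,x_0,S_c$ from Lemma 8. Since $V$ is rational, its direction space has a basis $v_1,\dots,v_e\in q\mathbb Z^{dn}$. Choose $y^*\in U$ and $\delta>0$ with $y^*\pm\delta v_j\in U$ for all $j$. Fix $s$ so large that $x_0\in F_s^n$, that $S_c\subseteq A_s^{k_c}$ for all $c$, and that (C3) holds with $F_s$ in place of $F$.

Let $f(x)=g+\sum_{i\in I}m_i(x_i)$ be an $N$-diffuse $s$-local polymorphism, with $N$ large. Constants in $O(\cdot)$ may depend on the data fixed above. They do not depend on $N$, $I$ or $f$.

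*Step 1: an affine function for each test.* Consider a pair $(c,\phi)$, where $\phi$ is a test of $R_c^{\mathbb B}$. Put $\phi_0=\phi-\phi(0)$. For $u\in F_s^{k_c}$ define $\ell_u\in H^*$ by $\ell_u(Y)=\phi_0(Y(u))$. The map $u\mapsto\ell_u$ is additive on a full lattice, so it extends to a linear map $\mathbb R^{dk_c}\to H^*$. Put
$$\gamma=\phi(g+m(x_0^c)),\qquad\sigma=\max_j\|\ell_{v_j^c}\|,$$
where $\sigma=0$ if $e=0$. On the convex set $U^I$ define the affine function
$$\Phi(\mathbf y)=\gamma+\sum_{i\in I}\ell_{y_i^c-x_0^c}(m_i).$$
The objects $\ell_u,\gamma,\sigma,\Phi$ all depend on the pair $(c,\phi)$. Let $p$ be the number of these pairs. By adding a dummy test, we may assume $p\ge1$.

*Step 2: a point far from all the zero sets.* We claim that some $\mathbf y\in U^I$ satisfies
$$|\Phi(\mathbf y)|\ge\eta\sigma\quad\text{for every pair},\qquad\eta:=\delta/(2p^2).\tag{2}$$

For a pair with $\sigma>0$, choose $j$ attaining the maximum in $\sigma$. The two points of $U^I$ given by
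$$y_i=y^*\pm\delta\operatorname{sgn}\big(\ell_{v_j^c}(m_i)\big)v_j$$
have $\Phi$-values that differ by $2\delta\sigma$. Choose a uniformly random point on the segment between them. For a pair with $\sigma=0$, choose any point of $U^I$. Make these choices independently, and let $\mathbf y$ be the average of the $p$ points.

Fix a pair with $\sigma>0$ and condition on the other choices. Then $\Phi(\mathbf y)$ is uniform on an interval of length $2\delta\sigma/p$. So the inequality in (2) fails with probability at most $\eta p/\delta=1/(2p)$. It holds trivially when $\sigma=0$. A union bound proves the claim. Fix such a $\mathbf y$.

*Step 3: the assignment.* Write $y_i=x_0+\sum_j\tau_{ij}v_j$. For each $j$, apply Lemma 9(a) to $(\tau_{ij})_i$ to obtain $Y_j\in H$. Define
$$z=g+m(x_0)+\sum_jY_j(v_j)\in G^n.$$
Since $v_j\in q\mathbb Z^{dn}$, we have
$$z\equiv g+m(x_0)\pmod{qG^n}.\tag{3}$$
For every pair $(c,\phi)$,
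$$\phi(z^c)=\gamma+\sum_j\ell_{v_j^c}(Y_j)=\Phi(\mathbf y)+O(\sigma/N).\tag{4}$$

*Step 4: a comparison tuple.* Fix $c$. By (C1), write $y_i^c=\sum_{r\in S_c}t_{ir}r$ as a convex combination. By (C3), choose integers $a_r$ with sum $1$ such that $x_0^c\equiv\sum_r a_rr\pmod{qF_s^{k_c}}$. Let $\pi:I\to S_c$ be given by Lemma 9(b).

Applying $f$ to the tuples $\pi(i)\in R_c^{\mathbb A}$ gives
$$w:=g+\sum_r m_r^\pi(r)\in R_c^{\mathbb B}.$$
Modulo $qG^{k_c}$, the choice of $\pi$ and (3) give
$$w\equiv g+\sum_r a_rm(r)\equiv g+m(x_0^c)\equiv z^c.$$

By (C2), each $r-x_0^c$ is a real combination of the vectors $v_j^c$, with coefficients independent of $f$. Thus $\|\ell_{r-x_0^c}\|=O(\sigma)$. Since $\sum_r m_r^\pi=m$, every test $\phi$ of $R_c^{\mathbb B}$ satisfies
$$\begin{aligned}\phi(w)&=\gamma+\sum_r\ell_{r-x_0^c}(m_r^\pi)\\&=\gamma+\sum_{i,r}t_{ir}\ell_{r-x_0^c}(m_i)+O(\sigma/N)=\Phi(\mathbf y)+O(\sigma/N).\end{aligned}\tag{5}$$

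If $\sigma=0$, then (4) and (5) give $\phi(z^c)=\phi(w)$. If $\sigma>0$ and $N$ is large enough, then (2), (4) and (5) show that $\phi(z^c)$ and $\phi(w)$ have the same sign.

So $z^c$ and $w$ have the same residue and the same test signs. Hence $z^c\in R_c^{\mathbb B}$ for every $c$. ∎

Lemma 7 and Proposition 10 complete the proof of Theorem 3, and hence of Theorem 1.

**Remark.** The dichotomy also holds for Presburger expansions of $(\mathbb N^b;+)$. The CSP of $(\mathbb N^b;+,R_1,\dots)$ is polynomial-time equivalent to that of $(\mathbb Z^b;+,\mathbb N^b,R_1,\dots)$. In one direction, constrain all variables to $\mathbb N^b$. In the other, write each variable that occurs only in addition constraints as a difference of two nonnegative variables.

## 6. The explicit classification over the integers

We now prove Theorem 2. Add affine addition to $\mathbb A$; this affects none of the three conditions. Here $F=G=H=\mathbb Z$, and we take all tests to have integer coefficients. Call $\mathbb A$ diffuse if $(\mathbb A,\mathbb A)$ is.

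For fixed $x$, the truth of $\lambda x\in R$ is eventually constant as $\lambda\to+\infty$ with $\lambda\equiv a\pmod q$. Its eventual value depends only on $ax\bmod q$ and on the signs at $x$ of the linear parts of the tests. In particular, $R^{[a]}$ has modulus $q$ and homogeneous tests.

Let $\mathbb A^{[a]}$ have the relations $R^{[a]}$. It contains addition and affine addition. If $R\subseteq R^{[a]}$ for all $R$, then $\mathbb A$ and $\mathbb A^{[a]}$ have the same satisfiable instances, since a solution in $\mathbb A^{[a]}$ can be multiplied by a large $\lambda\equiv a$.

### 6.1 Tractability

Case 1 is trivial. It suffices to show that the algorithm is correct for affine Horn structures and for conic Horn structures. (Tractability of the former is due to [BMMM].) Run it with a modulus $q$ divisible by all moduli in the Horn definitions, and suppose that it accepts.

Take the data of Lemma 8. Let $\mathcal E$ be the set of premises in the instance that do not hold identically on $V$. If a clause of a constraint $c$ has no premise in $\mathcal E$, then its conclusion holds on $S_c$, by (C2).

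In the affine case, choose $x\in V\cap(x_0+q\mathbb Z^n)$ violating every equation of $\mathcal E$. This is possible because finitely many proper affine subspaces of $V$ cannot cover a full lattice coset in $V$. An equation true on $S_c$ holds on $V^c$, by (C1). A congruence true on $S_c$ holds at $x^c$, by (C3). So $x$ is a solution.

In the conic case, choose a rational $y\in\operatorname{relint}U$ violating every equation of $\mathcal E$. Put $x=x_0+\lambda y$, where $\lambda$ is a large integer with $\lambda y\in q\mathbb Z^n$. Then $x/(\lambda+1)$ lies in $U$ and violates every equation of $\mathcal E$. By homogeneity, so does $x$ violate them. A homogeneous inequality true on $S_c$ holds at $x^c$ by (C1), and a congruence true on $S_c$ holds at $x^c$ by (C3). So $x$ is a solution.

### 6.2 Hardness

Assume that condition 1 fails. We show that condition 2 or 3 holds, or else Theorem 3 gives NP-hardness.

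Let $E_s$ be the set of integers $\lambda$ for which $x\mapsto\lambda x$ is a homomorphism $\mathbb A_s\to\mathbb A$. These sets decrease with $s$. Every $s$-local polymorphism has $g=0$, because it preserves $0+0=0$, and it has $m\in E_s$.

Multiplying all coefficients by a nonzero integer $\lambda$ preserves $N$-diffuseness. This is clear for (H1). For (H2), replace $K$ by $\{h:\lambda h\in K\}$.

We will use the following consequence of Lemma 9(b), valid for any semilinear expansion of $(\mathbb Z;+)$. Fix a finite subset $S$ of a relation $R$, points $y_+,y_-\in\operatorname{conv}S$, and $w\in\operatorname{aff}_{\mathbb Z}S$. Let $f$ be $N$-diffuse and $s$-local, with $s$ and $N$ large. Put
$$\sigma_+=\sum_{m_i>0}m_i,\qquad\sigma_-=\sum_{m_i<0}|m_i|,\qquad\sigma=\sigma_++\sigma_-.$$
Use the convex weights of $y_+$ for indices with $m_i\ge0$, and those of $y_-$ for the other indices. We obtain
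$$z=\sum_{r\in S}m_r^\pi r\in R,\qquad z\equiv mw\pmod q,\qquad z=\sigma_+y_+-\sigma_-y_-+O(\sigma/N).\tag{6}$$

#### Case A: some $E_s$ is finite

The sets $E_s$ stabilize at the set of endomorphisms of $\mathbb A$. This set is finite and closed under multiplication. It omits $0$ because condition 1 fails, so it is contained in $\{1,-1\}$.

We may assume that $\mathbb A$ is diffuse. For large $s$ we may take its $N$-diffuse polymorphisms to have $m=1$: if $m=-1$, then negation is an endomorphism and we use $-f$. Then $\sigma\ge N$ and $\sigma_-=(\sigma-1)/2$.

Fix a relation $R$. For every rational affine subspace $V$ we construct an affine Horn formula $\chi_V$ equivalent to $x\in V\to x\in R$. We use induction on $\dim V$. If $R\cap V$ is empty, take $x\in V\to\text{false}$.

Otherwise let $L=\operatorname{aff}_{\mathbb Z}(R\cap V)$. Choose a finite $S\subseteq R\cap V$ with $\operatorname{aff}_{\mathbb Z}S=L$, and choose $b\in S$. Let $\mathcal V$ consist of the subspaces $V\cap\{\phi=j\}$, where $\phi$ is a test that is nonconstant on $L$ and $j$ is an integer with $|j|\le|\phi(b)|$. They have smaller dimension than $V$. We claim that
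$$L\setminus\bigcup\mathcal V\subseteq R.\tag{7}$$

Let $x$ belong to the left side. Choose $y_\pm\in\operatorname{conv}S$ with $y_+-y_-=\epsilon(x-b)$ for some $\epsilon>0$, and apply (6) with $w=x$. Then $z\equiv x\pmod q$. Also $z\in L$ because $m=1$, so tests constant on $L$ agree at $x$ and $z$. Every other test satisfies
$$\phi(z)=\phi(y_+)+\epsilon\sigma_-(\phi(x)-\phi(b))+O(\sigma/N).$$
Since $|\phi(x)|>|\phi(b)|$, this has the sign of $\phi(x)$ for large $N$. Hence $x\in R$, which proves (7).

The lattice coset $L$ is defined by equations and congruences. By (7), we may take
$$\chi_V=(x\in V\to x\in L)\wedge\bigwedge_{V'\in\mathcal V}\chi_{V'}.\tag{8}$$
Taking $V$ to be the whole space gives condition 2.

#### Case B: every $E_s$ is infinite

Call $(\epsilon,b)\in\{\pm1\}\times\mathbb Z/q\mathbb Z$ *admissible* if every $E_s$ contains infinitely many integers of sign $\epsilon$ and residue $b$. Admissible pairs exist by the pigeonhole principle. They are closed under multiplication, because $0\ne\lambda\in E_s$ and $\lambda'\in E_{|\lambda|s}$ imply $\lambda\lambda'\in E_s$.

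Let $(1,a)$ be the product of all idempotents of this finite commutative semigroup. It is admissible, so $R\subseteq R^{[a]}$ for all $R$. Thus $\mathbb C=\mathbb A^{[a]}$ has the same CSP as $\mathbb A$, and we may assume that $\mathbb C$ is diffuse.

*Normalizing the polymorphisms.* Take $s$ so large that every combination of residue and test signs occurring in a relation of $\mathbb C$ occurs at a tuple with entries in $[-s,s]$. Since the tests are homogeneous, the coefficient sum $m$ of any $s$-local polymorphism $f$ of $\mathbb C$ is then an endomorphism of $\mathbb C$.

We have $m\ne0$, because $0\in R^{[a]}$ implies $0\in R$ and condition 1 fails. For every relation $R$ of $\mathbb A$ and every $x\in R$, we have $mx\in R^{[a]}$. Hence $(\operatorname{sgn}m,ma)$ is admissible. Some power of this pair is idempotent, so there is $j\ge1$ with $m^j>0$ and $m^ja\equiv a\pmod q$. Replacing $f$ by $m^{j-1}f$, we may assume that the diffuse polymorphisms we use satisfy
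$$m>0,\qquad ma\equiv a\pmod q.\tag{9}$$

*The Horn definition.* Now let $R$ be a $k$-ary relation of $\mathbb C$. A *cell* is a nonempty set of real points with prescribed signs of its homogeneous tests. Let $V$ range over the finitely many subspaces on which a subset of these tests vanishes, including the whole space. Let $K_V$ be the closed convex cone generated by $R\cap V$, and put $L_V=\operatorname{aff}_{\mathbb Z}(R\cap V)+q\mathbb Z^k$.

The cone $K_V$ is the sum of the closures of the cells meeting $R\cap V$. Indeed, suppose $r\in R\cap V$ lies in a cell and $u$ is an integer point in the closure of that cell. Then $r+jqu\in R\cap V$ for all integers $j\ge0$, so $u\in K_V$. In particular, $K_V$ is rational polyhedral. The formula
$$\bigwedge_V\big(x\in V\to x\in K_V\cap L_V\big)\tag{10}$$
is therefore conic Horn, and it holds on $R$.

Conversely, let $x\in\mathbb Z^k$ satisfy (10). Let $V$ be cut out by the tests vanishing at $x$, and let $\Omega$ be the cell of $x$. Then $\Omega$ is open in $V$ and invariant under positive scaling. Also $R\cap V$ is nonempty, since $x\in L_V$.

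The cell $\Omega$ contains a point $y\in\operatorname{conv}(R\cap V)$. This is clear if $\Omega=V$. Otherwise $0\notin\Omega$, and we approximate $x\in K_V$ by a nonnegative combination of points of $R\cap V$ and rescale.

Choose $w\in\operatorname{aff}_{\mathbb Z}(R\cap V)$ with $w\equiv x\pmod q$. The set $R\cap V$ is closed under multiplication by $1+q$. So there is a finite $S\subseteq R\cap V$ with $y,2y\in\operatorname{conv}S$ and $w\in\operatorname{aff}_{\mathbb Z}S$. Apply (6) with $y_+=2y$ and $y_-=y$. This gives $z\in R\cap V$ with
$$z=(2\sigma_+-\sigma_-)y+O(\sigma/N).$$

By (9), $2\sigma_+-\sigma_-\ge\sigma/2>0$, so $z\in\Omega$ for large $N$. Also $az\equiv amw\equiv ax\pmod q$. Membership in a relation of $\mathbb C$ depends only on the cell and on this residue, so $x\in R$. Thus (10) defines $R$, and condition 3 holds.

### 6.3 Effectivity

The candidate formulas (8) and (10) can be computed without any assumption of diffuseness, using a decision procedure for Presburger arithmetic. To compute $\operatorname{aff}_{\mathbb Z}(R\cap V)$, keep adding to $S$ a point of $R\cap V$ outside $\operatorname{aff}_{\mathbb Z}S$. This terminates because ascending chains of subgroups of $\mathbb Z^k$ stabilize. To compute $K_V$, test which cells meet $R\cap V$.

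Now perform three checks:

- whether condition 1 holds;
- whether the formulas (8) define all relations of $\mathbb A$;
- whether, for some $a$, all inclusions $R\subseteq R^{[a]}$ hold and the formulas (10) define all relations of $\mathbb A^{[a]}$.

If one check succeeds, the CSP is in P by Section 6.1. If all fail, it is NP-complete by Section 6.2 and Lemma 6. This proves Theorem 2. ∎

## References

- **[ALMSS]** S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45 (1998).
- **[AS]** S. Arora, S. Safra. Probabilistic checking of proofs: a new characterization of NP. *J. ACM* 45 (1998).
- **[BBKO]** L. Barto, J. Bulín, A. Krokhin, J. Opršal. Algebraic approach to promise constraint satisfaction. *J. ACM* 68 (2021).
- **[BGWZ]** J. Brakensiek, V. Guruswami, M. Wrochna, S. Živný. The power of the combined basic linear programming and affine relaxation for promise constraint satisfaction problems. *SIAM J. Comput.* 49 (2020).
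- **[BJO]** M. Bodirsky, P. Jonsson, T. von Oertzen. Essential convexity and complexity of semi-algebraic constraints. *Log. Methods Comput. Sci.* 8 (2012).
- **[BK]** D. Banakh, M. Kozik. Injective hardness condition for PCSPs. arXiv:2405.10774.
- **[BMM]** M. Bodirsky, B. Martin, A. Mottet. Discrete temporal constraint satisfaction problems. *J. ACM* 65 (2018).
- **[BMMM]** M. Bodirsky, B. Martin, M. Mamino, A. Mottet. The complexity of disjunctive linear Diophantine constraints. MFCS 2018; arXiv:1807.00985.
- **[GLS]** M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
- **[JL]** P. Jonsson, T. Lööw. Computational complexity of linear constraints over the integers. *Artificial Intelligence* 195 (2013).
- **[JT]** P. Jonsson, J. Thapper. Constraint satisfaction and semilinear expansions of addition over the rationals and the reals. *J. Comput. System Sci.* 82 (2016); arXiv:1506.00479.
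- **[K]** S. Khot. Hardness results for coloring 3-colorable 3-uniform hypergraphs. FOCS 2002.
- **[KB]** R. Kannan, A. Bachem. Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix. *SIAM J. Comput.* 8 (1979).
- **[L]** H. W. Lenstra, Jr. Integer programming with a fixed number of variables. *Math. Oper. Res.* 8 (1983).
- **[LMZ]** A. Larrauri, A. Mottet, S. Živný. Equations over finite monoids with infinite promises. arXiv:2502.06762.
- **[P]** L. Pieper. Discrete temporal CSPs et al. arXiv:2610.21967.
- **[R]** R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27 (1998).
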